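\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\ED{\mathcal{E}}
\def\I{\mathcal{I}}
\def\Osc{\operatorname{Osc}}
\def\eref#1{(\ref{#1})}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Anomalous fast diffusion from perpetual homogenization: the $t^{4/3}$ law on the randomly oriented Manhattan lattice.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random walk on $\Z^2$ in which every row and every column is a one-way street with an independent random orientation, and more generally a walk carried by two crossed random shear flows. It was predicted in 1989--90 that the mean squared displacement grows like $t^{4/3}$. We prove this, with upper and lower bounds that differ only by a constant factor. We also show that in a typical medium the exit time from a ball of radius $r$ is of order $r^{3/2}$, and that two walkers in the same medium separate at the rate $t^{2/3}$. The medium contains infinitely many scales, with no separation between them and no small parameter. The proof rests on a sharp oscillation inequality for harmonic functions, which we deduce from a geometric property of the level lines of additive Brownian motion.
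\end{abstract}

\section{Introduction}
Owhadi \cite{Ow03} showed in dimension one that a diffusion becomes anomalous when its medium has infinitely many scales, because homogenization is then never completed. One of the main motivations for this point of view is fast transport by incompressible flows. The known ways of extracting an exponent from it use either an explicit formula, as in dimension one or for a single shear flow, or a small parameter that makes each new scale a perturbation of the previous ones.

This paper determines the exponent in a classical model where neither is available (subsection \ref{ssMain}). We do not follow the effective diffusivity from one scale to the next. We show that if it ever fell far below its predicted size, the level curves of some harmonic function would have to follow the streamlines of the flow (subsection \ref{ssOsc}). We then show that the streamlines are too tortuous for this to happen (subsection \ref{ssLevel}).

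\subsection{History}
For a single random shear flow the mean squared displacement grows like $t^{3/2}$ \cite{MdM80}. Shear flows with many scales are treated in \cite{AM90,BO02}. There the transverse coordinate is a Brownian motion, which makes the problem solvable. Multi-scale homogenization in higher dimensions is developed in \cite{BO03,Ow04}, where the quantitative estimates require a large enough ratio between successive scales.

Redner \cite{Re89} and Bouchaud, Georges, Koplik, Provata and Redner \cite{BGKPR} considered two crossed shear flows, each of which drives the particle across the layers of the other. They predicted the law $t^{4/3}$. To our knowledge the best rigorous bounds are those of Ledger, T\'oth and Valk\'o \cite{LTV18}. They restate the conjecture and prove that the mean squared displacement lies between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace transforms.

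The prediction is the case $\gamma=1/2$ of the law $t^{2/(2-\gamma)}$, where $\gamma$ is the Hurst exponent of the stream function \cite{BG90}. Armstrong, Bou-Rabee and Kuusi \cite{ABK26} recently proved this law in every dimension when $\gamma$ is small enough and each scale has a finite range of dependence. Both hypotheses fail in our model.

\subsection{The model}
Let $(\xi_j)_{j\in\Z}$ and $(\zeta_i)_{i\in\Z}$ be independent random variables with a common law such that
\begin{equation}\label{hyp}
|\xi_0|\le 1,\qquad \E[\xi_0]=0,\qquad \sigma^2:=\E[\xi_0^2]>0 .
\end{equation}
The velocity at the site $(i,j)$ is $b(i,j)=(\xi_j,\zeta_i)$. For neighbors $z\sim z'$ put $b(z,z')=b(z)\cdot(z'-z)=-b(z',z)$. Let $y_t$ be the walk with generator
\begin{equation}
Lf(z)=\frac12\sum_{z'\sim z}\big(1+b(z,z')\big)\big(f(z')-f(z)\big).
\end{equation}
When $\xi_0=\pm1$, this is the walk on the randomly oriented Manhattan lattice.

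The stream function is $\psi(x)=S_2(x_2)-S_1(x_1)$. Here $S_1,S_2$ are continuous, vanish at $0$, and have slopes $\zeta_i$ on $[i-\frac12,i+\frac12]$ and $\xi_j$ on $[j-\frac12,j+\frac12]$ respectively. Each dyadic scale $2^k$ contributes a term of size $2^{k/2}$ to $\psi$.

We write $P_x,E_x$ for the law of the walk in a fixed medium and $\P,\E$ for the law of the medium. The norm of $L^q(\P)$ is $\|\cdot\|_q$, and $\PP=\E P_0$ is the averaged law, with expectation $\EE$.

The total jump rate is $2$, and the walk leaves every finite set almost surely. The counting measure is invariant. Hence the medium seen from the walk, and the increments of the walk, are stationary under $\PP$. The adjoint $L^*$ is obtained by changing $b$ into $-b$, which preserves \eref{hyp}.

We use the supremum norm $|\cdot|$ on $\R^2$ and put $\Lambda(z,r)=\{z'\in\Z^2:|z'-z|\le r\}$. The cycle $\{|z'-z|=r\}$ is called the \emph{ring} of radius $r$ around $z$. We write $\tau(r)=\inf\{t:|y_t|\ge r\}$. The expected time spent at $y$, starting from $x$, is $G(x,y)$, and $G_r(x,y)$ counts only the time before $\tau(r)$. ``Dyadic'' means equal to a power of $2$. Constants may depend on the law of $\xi_0$.

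\section{Main results}
\subsection{Super-diffusive behavior}\label{ssMain}
As in \cite{Ow03}, we measure the anomaly through the mean squared displacement, the exit times and the transition probabilities.

\begin{Theorem}\label{thMSD}
There is a constant $C$ such that for all $t\ge1$
\begin{equation}
C^{-1}t^{4/3}\le \EE\big[|y_t|^2\big]\le \EE\big[\sup_{s\le t}|y_s|^2\big]\le C\,t^{4/3}.
\end{equation}
\end{Theorem}

\begin{Theorem}\label{thExit}
For all $q<\infty$, $\epsilon>0$ and all integers $r\ge1$,
\begin{equation}\label{eqExit}
\big\|\max_x E_x[\tau(r)]\big\|_q\le C_q\,r^{3/2},\qquad
\P\big[E_0[\tau(r)]\le\epsilon r^{3/2}\big]\le C\epsilon^{4/3}.
\end{equation}
In almost every medium, $E_0[\tau(r)]=r^{3/2+o(1)}$, and $P_0$-almost surely $\sup_{s\le t}|y_s|=t^{2/3+o(1)}$.
\end{Theorem}

\begin{Theorem}\label{thSpread}
For all $q<\infty$ one has $\|G(0,x)\|_q\le C_q(1+|x|)^{-1/2}$. For $0<\epsilon<1$ and $t\ge\epsilon^{-2}$,
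\begin{equation}\label{eqSpread}
\E\Big[\sup_{z\in\R^2}P_0\big[|y_t-z|\le\epsilon t^{2/3}\big]\Big]\le C\epsilon^{1/8}.
\end{equation}
\end{Theorem}

\begin{Remark}
By \eref{eqSpread} and theorem \ref{thMSD}, the variance of $y_t$ in a typical \emph{fixed} medium is of order $t^{4/3}$. So two independent walkers in the same medium are at a distance of order $t^{2/3}$, which is Richardson's type of dispersion. We do not prove convergence of the rescaled walk, and the method is two-dimensional.
\end{Remark}

\subsubsection{Description of the proofs}
The stream function varies by $R^{1/2}$ across a box of size $R$. One therefore expects a conductivity of order $R^{1/2}$ at that scale, and a crossing time $R^2/R^{1/2}$. The main step is the lower bound on the conductivity (theorem \ref{thOsc}).

Suppose it fails, and look at a scale $R$ where it fails more badly than at all smaller scales. There is then a harmonic function $u$ of oscillation $1$ whose dissipation is $o(R^{1/2})$. Since dissipation is negligible against convection, the level curves of $u$ become level lines of $\psi$ in the limit. Since the smaller scales behave better than $R$, these curves are well spread out: two typical ones share at most about $\rho^{-1/2}$ boxes of size $\rho R$.

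This is impossible. Two level lines of $\psi$ are close, at resolution $\rho R$, with probability about $\rho^{1/2}$. When they are close, they share more than $\rho^{-1-c}$ boxes (theorem \ref{thLevel}).

Compactness arguments in homogenization go back to \cite{AL87}. The role of first integrals as the obstruction to mixing by a strong flow appears in \cite{BHN05,CKRZ08}. The role of the level sets of a planar stream function appears in \cite{ABC14,BBDM26}.

\subsection{An oscillation inequality for harmonic functions}\label{ssOsc}
Let $\ED(u;A)$ be the sum of $|u(z)-u(z')|^2$ over the edges with both ends in $A$. We say that $u$ is \emph{harmonic in} $\Lambda(z,r)$ if it is defined there and $Lu=0$ on $\Lambda(z,r-1)$. Let $\Theta(z,r)$ be the smallest constant such that
\begin{equation}\label{defTheta}
\Osc_{\Lambda(z,r)}(u)^2\le\Theta(z,r)\,\ED\big(u;\Lambda(z,2r)\big)
\end{equation}
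for all $u$ harmonic in $\Lambda(z,2r)$.

By the maximum principle, the oscillation on the left is at most the oscillation on each ring of radius $k\in[r,2r]$. The Cauchy--Schwarz inequality on these rings gives $\Theta\le16$ in every medium. The flow improves this bound by a power.

\begin{Theorem}\label{thOsc}
For all $q<\infty$ and all dyadic $R$, one has $\|\Theta(0,R)\|_q\le C_qR^{-1/2}$.
\end{Theorem}

\subsection{Level lines of the limiting stream function}\label{ssLevel}
Let $W_1,W_2$ be independent two-sided Brownian motions and $\Psi(x)=W_2(x_2)-W_1(x_1)$. A \emph{level line} of a function is a compact connected set, not reduced to a point, on which the function is constant. For a finite Borel measure $\mu$ on the compact subsets of $\R^2$, with the Hausdorff metric, define its \emph{overlap} at scale $\rho$ by
\begin{equation}
\I_\rho(\mu)=\rho^{-2}\int_{\R^2}\mu\big\{\Gamma:\operatorname{dist}(x,\Gamma)<\rho\big\}^2dx .
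\end{equation}

\begin{Theorem}\label{thLevel}
There is $\beta\in(\frac12,1)$ such that, almost surely, every probability measure $\mu$ carried by the level lines of $\Psi$ satisfies $\limsup_{\rho\to0}\rho^\beta\I_\rho(\mu)=\infty$.
\end{Theorem}

When $\xi_0=\pm1$, the level lines of $\psi$ are the contours of corner percolation, whose mean length exponent $(1+\sqrt{17})/4$ was computed by Pete \cite{Pe08}. See \cite{DM17} for additive Brownian motion. The idea that an excursion of one coordinate forces the other to backtrack is taken from \cite{Pe08}. We need an estimate that is uniform over all levels, so we prove it directly.

\section{Proofs}
\subsection{Level lines: theorem \ref{thLevel}}
\subsubsection{Climbs and dips}
A \emph{climb} of height $H$ is a continuous function $X$ on a compact interval that goes from $0$ to $H$ and lies strictly between these values in the interior. We write $T_c$ for its first passage at $c$. A \emph{dip} is an excursion of $X$ below its running maximum. It has a top $c$ and a depth $d$, and its minimum cuts it into two \emph{halves}.

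A climb is \emph{standard} if it is a three-dimensional Bessel process started at $0$ and stopped at $T_H$. We use three classical consequences of It\^o's excursion theory and of Williams' decompositions (\cite{Wi74}, and chapters VII and XII of \cite{RY99}).
\begin{enumerate}
\item[(B1)] If $X$ is standard, so is $H-X(T_H-\cdot)$. Hence for $0<d<c\le H$, the part of $X$ from its last passage at $c-d$ before $T_c$ up to $T_c$ is, after subtracting $c-d$, a standard climb of height $d$.
\item[(B2)] The pairs $(c,d)$ of a standard climb form a Poisson process with density $d^{-2}$ on $\{0<d<c<H\}$. Given these pairs, the halves of the dips, read from bottom to top, are independent standard climbs.
\item[(B3)] Fix a grid $c_0+H\Z$ and a Brownian motion on $[0,\infty)$. A \emph{crossing} of a band of the grid is an interval on which the motion goes from one edge of the band to the other, staying strictly inside. The successive crossings of the various bands, read from bottom to top, are independent standard climbs.
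\end{enumerate}

\begin{Lemma}\label{lemZ}
Let $Z=2\sum d^\kappa$, the sum being over the dips of a standard climb of height $1$. There is $\kappa\in(2,3)$ such that $\E[1/Z]\le2$ and $\E[Z^{-2}]<\infty$.
\end{Lemma}
\begin{proof}
By (B2), $\E[e^{-\lambda Z}]=e^{-\phi_\kappa(\lambda)}$ with
\[
\phi_\kappa(\lambda)=\int_0^1\big(1-e^{-2\lambda s^\kappa}\big)(1-s)s^{-2}\,ds .
\]
For $\kappa\le3$ and $\lambda\ge1$ one has $\phi_\kappa\ge\phi_3\ge c\lambda^{1/3}$. So all negative moments of $Z$ are finite, and $\E[1/Z]=\int_0^\infty e^{-\phi_\kappa}d\lambda$ is continuous in $\kappa\in[2,3]$. Put $v=\sqrt{2\lambda}$. Since $1-e^{-x}>x/(1+x)$ and $\arctan s\ge s/\sqrt{1+s^2}$,
\[
\phi_2(\lambda)>\int_0^1\frac{v^2(1-s)}{1+v^2s^2}\,ds=\int_0^v\arctan s\,ds\ge\sqrt{1+v^2}-1 .
\]
Thus for $\kappa=2$ we get $\E[1/Z]<\int_0^\infty v\,e^{1-\sqrt{1+v^2}}dv=2$. We conclude by continuity.
\end{proof}

\subsubsection{Runs and their children}
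Fix a level $a$ and a tolerance $\eta>0$. A \emph{run} of height $H$ is a rectangle $I_1\times I_2$, with an orientation of each side, such that $W_1$ on $I_1$ and $W_2-a$ on $I_2$ become climbs $X_1,X_2$ of height $H$ after subtracting the same constant. The run is \emph{standard} if $X_1$ and $X_2$ are independent and standard.

An \emph{$\eta$-path} is a continuous path along which $|\Psi-a|<\eta$. It \emph{traverses} the run if one of its sub-paths lies in $I_1\times I_2$ and joins a point where $X_1,X_2\le2\eta$ to a point where $X_1,X_2\ge H-2\eta$.

Take a dip of $X_i$ with top $c$ and depth $d$, and let $j$ be the other index. Pair either half of this dip with the part of $X_j$ described in (B1). This gives a run of height $d$, which we call a \emph{child}. We give it the weight
\[
p=\frac{d^\kappa}{2Z_i},\qquad Z_i=2\sum_{\text{dips of }X_i}d^\kappa .
\]
The weights of all the children add up to $1$.

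Distinct children have disjoint interiors. This is clear if they come from the same $X_i$. Otherwise, say that the dip of $X_i$ has the higher top $c$. The $i$-th side of its child begins at or after $T^i_c$, and the $i$-th side of the other child ends at or before $T^i_c$.

If the run is standard, then by (B1) and (B2) each child coming from $X_i$ is standard given the tops and depths of the dips of $X_i$. These data determine its weight. Moreover, by scaling and lemma \ref{lemZ},
\begin{equation}\label{eqContract}
\E\Big[\sum_{\text{children}}p^2(H/d)^\kappa\Big]=\tfrac12\E[1/Z]\le1 .
\end{equation}

Suppose $H\ge100\eta$. We call a child \emph{safe} if:
\begin{enumerate}
\item[(S1)] $d\ge4\sqrt{\eta H}$ and $c<H-2\eta$;
\item[(S2)] neither $X_1$ nor $X_2$ returns to $[0,2\eta]$ after reaching $\sqrt{\eta H}$;
\item[(S3)] $X_j>c-d+\eta$ on $[T^j_{c-\eta},T^j_{c+\eta}]$.
\end{enumerate}

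\begin{Lemma}\label{lemSafe}
An $\eta$-path that traverses a run traverses each of its safe children. For a standard run, the expected total weight of the unsafe children is at most $C\sqrt{\eta/H}$.
\end{Lemma}
\begin{proof}
Follow the sub-path from its low end to its high end, and let $s_i,s_j$ be its coordinates along the oriented sides. By (S1) and (S2), at the start $s_i<T_c^i$ and $s_j<T^j_c$. At the end $X_i>c$, so $s_i$ has passed the dip. Until $s_i$ first reaches the end of the dip we have $X_i\le c$. During that time $X_j<c+\eta$, and therefore $s_j<T^j_{c+\eta}$.

Within that time, for each half of the dip, there is a piece of the path that keeps $s_i$ in this half and joins its top to its bottom. Run this piece from top to bottom. At the top $X_j>c-\eta$, so $s_j>T^j_{c-\eta}$. At the bottom $X_j<c-d+\eta$, so $s_j<T^j_{c-\eta}$ by (S3). Let $t_1$ be the last time at which $s_j=T^j_{c-\eta}$, and let $t_2$ be the next time at which $X_j=c-d+\eta$. By (S3), $T^j_{c-\eta}$ belongs to the $j$-th side of the child, and so does $s_j$ throughout $[t_1,t_2]$. Both heights exceed $c-2\eta$ at $t_1$, and both are below $c-d+2\eta$ at $t_2$. So the child is traversed.

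For the second claim, scale to $H=1$. By (B2), the sum of $d^\kappa$ over the dips that violate (S1) has $L^2$ norm at most $C\sqrt\eta$. Since $\E[Z^{-2}]<\infty$, their expected weight is at most $C\sqrt\eta$. A three-dimensional Bessel process returns from $\sqrt\eta$ to $2\eta$ with probability $2\sqrt\eta$, which bounds the failure of (S2). If (S1) holds and (S3) fails, then $X_j$ has a dip with top in $[c-\eta,c+\eta]$ and depth at least $d/2$. As $X_j$ is independent of $X_i$, this has conditional probability at most $4\eta/d\le\sqrt\eta$.
\end{proof}

Fix a small $\epsilon>0$ and a height $H_0$, and put $h=\eta^{1-\epsilon}$. Starting from a run of height $H_0$, take children repeatedly, stopping as soon as the height is at most $h$. The final runs are the \emph{leaves}. The weight $g$ of a leaf is the product of the weights along its ancestry. A leaf is \emph{safe} if every step of its ancestry is safe. The initial run is \emph{good} if
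\begin{equation}\label{eqGood}
\sum_{\text{safe leaves}}g\ge\frac12\qquad\text{and}\qquad\sum_{\text{leaves}}g^2\le\eta^{\kappa-4\epsilon}.
\end{equation}

\begin{Lemma}\label{lemGood}
For small $\eta$, a standard run of height $H_0$ is good with probability at least $1-\eta^{\epsilon/3}$.
\end{Lemma}
\begin{proof}
Descend at random, choosing each child with probability equal to its weight. Let $H_k$ be the successive heights, $p_k$ the successive weights and $n$ the number of steps. Each run met is standard given the earlier heights and weights, so the pairs $(p_k,H_k/H_{k-1})$ are i.i.d. In particular $\E[n]\le C\ln(1/\eta)$. By lemma \ref{lemSafe}, the expected weight of the unsafe leaves is at most $C\eta^{\epsilon/2}\ln(1/\eta)$.

By \eref{eqContract}, $p_1\cdots p_k(H_0/H_k)^\kappa$ is a nonnegative supermartingale. Therefore
\[
\E\Big[\sum_{\text{leaves}}g^2\Big]=\E[p_1\cdots p_n]\le(h/H_0)^\kappa\le C\eta^{\kappa-3\epsilon}.
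\]
Markov's inequality gives the result.
\end{proof}

\subsubsection{End of the proof}
Fix $\beta\in(\frac12,\frac{\kappa-1}2)$ and an integer $n>6/\epsilon$. The function $W_1$ cannot be constant on a level line, for then both projections of the line would be points. So, after translating and restricting $\mu$ to a set of positive measure, we may assume the following.
\begin{itemize}
\item $W_1,W_2$ are Brownian motions on $[0,\infty)$, and the lines lie in $[1,N]^2$.
\item On each line the range of $W_1$ contains $[c_0-H_0,\,c_0+(n+1)H_0]$, for fixed rationals $c_0$ and $H_0>0$.
\end{itemize}
There are only countably many such choices. We use the $n$ bands $[c_0+kH_0,c_0+(k+1)H_0]$, $0\le k<n$.

Let $\eta$ be dyadic and $a\in\eta\Z$. In each band, choose one of the first $N'$ crossings by $W_1$ and one of the first $N'$ crossings by $W_2-a$. By (B3) this gives $n$ independent standard runs, and all are bad with probability at most $\eta^2$. By the Borel--Cantelli lemma, almost surely, for every $N'$ and all small $\eta$, every such choice with $|a|\le N'$ contains a good run.

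We take $N'$ larger than $\sup_{[0,N+1]^2}|\Psi|+1$, and larger than the number of crossings of any band of height $H_0$ that meet $[0,N+1]$. This number is finite by uniform continuity. Below, constants may depend on the Brownian paths.

Put $\rho=4\eta^{2-6\epsilon}$. Let $\Gamma$ be one of our lines, and choose $a\in\eta\Z$ within $\eta/2$ of its level. As $\Gamma$ is connected, any two of its points are joined by an $\eta$-path that stays within $\rho/4$ of $\Gamma$. Choose the two points with extreme values of $W_1$.

We claim that this path traverses a run in each band. Along it $W_2-a$ goes from below the band to above it, so one of its sub-paths runs across a crossing by $W_2-a$. On a further sub-path, $W_1$ goes from the bottom of the band plus $\eta$ to the top minus $\eta$, staying between these values. This happens inside one component of the set where $W_1$ lies in the open band. Only finitely many components that meet $[0,N+1]$ have oscillation at least $H_0/2$. Each of these that is not a crossing stays at a positive distance from one edge of the band. So for small $\eta$ our component is a crossing, which proves the claim.

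One of these $n$ runs is good. By lemma \ref{lemSafe}, $\Gamma$ passes within $\rho/4$ of all its safe leaves. We can therefore partition the lines into at most $C/\eta$ Borel classes $\mathcal G$, where the lines of one class pass within $\rho/4$ of all the safe leaves of one good run.

Safe leaves have heights in $[\eta,h]$. Almost surely, on any compact set, the oscillation of Brownian motion over every interval of small length $\ell$ lies between $\ell^{1/2+\epsilon}$ and $\ell^{1/2-\epsilon}$. So the sides of the safe leaves lie between $\eta^{2+5\epsilon}$ and $\rho/4$. The leaves of one run have disjoint interiors, so at most $C\eta^{-22\epsilon}$ safe ones lie within $\rho$ of any given point.

For each safe leaf let $m$ be the infimum of $\mu\{\Gamma\in\mathcal G:\operatorname{dist}(x,\Gamma)<\rho\}$ over the points $x$ within $\rho/4$ of its center. Then $m\ge\mu(\mathcal G)$, and \eref{eqGood} gives
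\[
\tfrac14\mu(\mathcal G)^2\le\Big(\sum g\,m\Big)^2\le\eta^{\kappa-4\epsilon}\sum m^2\le C\eta^{\kappa-26\epsilon}\,\I_\rho(\mu|_{\mathcal G}).
\]
Since $\sum_{\mathcal G}\I_\rho(\mu|_{\mathcal G})\le\I_\rho(\mu)$, summing over the classes with the Cauchy--Schwarz inequality gives $1\le C\eta^{\kappa-1-26\epsilon}\,\I_\rho(\mu)$. For $\epsilon$ small enough we have $(\kappa-1-26\epsilon)/(2-6\epsilon)>\beta$, and theorem \ref{thLevel} follows. \qed

\subsection{The oscillation inequality: theorem \ref{thOsc}}
From now on $\beta$ is given by theorem \ref{thLevel}, and we fix $\alpha\in(\beta/2,1/2)$. For an oriented edge $e=(z,z')$, write $\nabla w(e)=w(z')-w(z)$ and let $\psi(e)$ be the value of $\psi$ at the midpoint of $e$. Put $\Psi_R(x)=R^{-1/2}\psi(Rx)$.

\subsubsection{From small dissipation to level lines}
\begin{Lemma}\label{lemStokes}
For every simple oriented cycle $\mathcal C$ of $\Z^2$ and every function $w$,
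\[
\Big|\sum_{e\in\mathcal C}\psi(e)\nabla w(e)\Big|\le\sum_{z\text{ inside }\mathcal C}|Lw(z)|+2\sum_{e}|\nabla w(e)|,
\]
where the last sum is over the edges on or inside $\mathcal C$ that have an endpoint on $\mathcal C$.
\end{Lemma}
\begin{proof}
The sum of $\nabla w$ around a face is zero. Multiply it by the value of $\psi$ at the center of the face, and sum over the faces inside $\mathcal C$, all oriented counterclockwise. An edge of $\mathcal C$ contributes $\psi(e)\nabla w(e)$, up to an error $\frac12|\nabla w(e)|$. An inner edge contributes $b(e)\nabla w(e)$, because $b(e)$ is the value of $\psi$ on the face to its left minus the value on the face to its right. In $\sum_zLw(z)$, an edge with both ends inside also contributes $b(e)\nabla w(e)$, and an edge with one end on $\mathcal C$ contributes at most $|\nabla w(e)|$ in absolute value.
\end{proof}

The next proposition is deterministic. We write $o_r(z)=\Osc_{\Lambda(z,r)}(u)$.

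\begin{Proposition}\label{propLimit}
Let $R\to\infty$ along a sequence of dyadic integers, with one medium for each $R$. Assume that on $[-2,2]^2$ the functions $\Psi_R$ have bounded $\alpha$-H\"older norms and converge uniformly to a function $\Psi_\infty$. For each $R$ let $u$ be harmonic in $\Lambda=\Lambda(0,2R)$, with minimum $0$ and maximum $1$ on $\Lambda(0,R)$. Assume that $\ED:=\ED(u;\Lambda)=o(R^{1/2})$ and that
\begin{equation}\label{eqReg}
R^{-2}\sum_{|z|\le3R/2}o_r(z)^2\le C(r/R)^{2-\beta}\qquad\text{for all dyadic }r\le R/16 .
\end{equation}
Then there is a probability measure $\mu$ on the level lines of $\Psi_\infty$ such that $\I_\rho(\mu)\le C'\rho^{-\beta}$ for all $\rho\le2^{-7}$.
\end{Proposition}

\begin{proof}
\emph{Step 1: level curves of $u$.} Take $z_0,z_1\in\Lambda(0,R)$ with $u(z_0)=0$ and $u(z_1)=1$. For $t\in[0,1)$ define the following sets.
\begin{itemize}
\item $A_t$ is the component of $\{u\le t\}$ in $\Lambda$ that contains $z_0$.
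\item $B_t$ is the component of $\Lambda\setminus A_t$ that contains $z_1$.
\item $F_t=\Lambda\setminus B_t$.
\end{itemize}
Both $F_t$ and $B_t$ are connected, and $F_t$ increases with $t$. By the maximum principle both reach the boundary of $\Lambda$. Moreover
\begin{equation}\label{eqCut}
z\in F_t,\quad z'\in B_t,\quad z\sim z'\qquad\Longrightarrow\qquad u(z)\le t<u(z').
\end{equation}
By planar duality, the edges between $F_t$ and $B_t$ are those crossed by a simple dual path with both ends outside $\Lambda$. This path separates $z_0$ from $z_1$, so it meets $[-R,R]^2$. It therefore contains an arc $\Gamma_t\subset[-\frac54R,\frac54R]^2$ of diameter at least $R/4$, which we choose as a function of the set $F_t$. Let $\mu_R$ be the law of $\Gamma_t/R$ when $t$ is uniform in $[0,1)$.

For $r\le R/16$ and $|z|\le4R/3$, let $T(z)$ be the set of $t$ such that the ring of radius $r$ around $z$ meets both $F_t$ and $B_t$. This is an interval, and by \eref{eqCut} its length is at most $o_r(z)$. If $\Gamma_t$ passes within $r/2$ of $z$, then it crosses the ring, so $t\in T(z)$. Taking $r$ dyadic in $[4\rho R,8\rho R]$, we deduce from \eref{eqReg} that $\I_\rho(\mu_R)\le C'\rho^{-\beta}$ for large $R$.

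Let $\mu$ be a weak subsequential limit of $\mu_R$. It is carried by connected sets of diameter at least $1/4$. The condition $\operatorname{dist}(x,\Gamma)<\rho$ is open, so by Fatou's lemma $\mu$ satisfies the same bound. It remains to prove that
\begin{equation}\label{eqConst}
R^{-1/2}\Osc_{\Gamma_t}(\psi)\to0\quad\text{in measure with respect to }t.
\end{equation}

\emph{Step 2: comparing $\psi$ at two places.} Fix a small dyadic $\epsilon$, and put $r=\epsilon R$ and $\delta=\epsilon^2$. Let $f$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $w_t=f((u-t)/\delta)$. For $t<1-\delta$, define $\tilde w$ to be $0$ on $F_t$, to be $1$ on $B_{t+\delta}$, and to be $w_t$ elsewhere.

By \eref{eqCut}, $\nabla\tilde w=\nabla w_t$ on every edge, except those contained in $F_t$ or in $B_{t+\delta}$, where $\nabla\tilde w=0$. By \eref{eqCut} and Taylor's formula, $|\nabla\tilde w|\le C\delta^{-2}|\nabla u|^2$ on every edge that touches $F_t\cup B_{t+\delta}$. At the other interior sites $L\tilde w=Lw_t$, and this is of second order in $\nabla u$ because $Lu=0$. Hence
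\[
\sum_{|z|<2R}|L\tilde w(z)|\le C\delta^{-2}\ED .
\]
For a site $z$ define
\[
D_t(z)=\max_S\Big|\sum_{e\in S}\big(\psi(e)-\psi(z)\big)\nabla w_t(e)\Big|+2\sum_{e}|\nabla w_t(e)| .
\]
Here $S$ runs over the arcs of the ring of radius $r$ around $z$, and the last sum is over the edges touching this ring.

Suppose that $t$ and $t+\delta$ belong to both $T(z)$ and $T(z')$, with $|z-z'|>2r$. Each of the two rings contains an arc from $F_t$ to $B_{t+\delta}$ whose inner sites avoid both sets. Along each arc the increments of $\tilde w$ add up to $1$. Join the two arcs by a simple path in $F_t$ and a simple path in $B_{t+\delta}$. This gives a simple cycle, and lemma \ref{lemStokes} applied to $\tilde w$ yields
\begin{equation}\label{eqCompare}
|\psi(z)-\psi(z')|\le D_t(z)+D_t(z')+C\delta^{-2}\ED .
\end{equation}

\emph{Step 3: the errors are small.} We use the dyadic form of Young's estimate. For $s=8r,4r,\dots,1$, cut the ring into nested arcs $J$ of $s$ edges. Let $\psi^s$ be constant on each $J$, equal to the value of $\psi$ at the midpoint of $J$, and put $\psi^{16r}=\psi(z)$. Then
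\[
\psi(e)-\psi(z)=\sum_s(\psi^s-\psi^{2s})(e),\qquad|\psi^s-\psi^{2s}|\le CR^{1/2}(s/R)^\alpha .
\]
So the first term of $D_t(z)$ is at most $CR^{1/2}\sum_s(s/R)^\alpha\sum_J\Osc_J(w_t)$.

For every set $J$ one has $\int_\R\Osc_J(w_t)\,dt=\Osc_J(u)$. For an arc of $s$ edges this is at most the value of $o_s$ at its first site. Averaging over $z$ and using \eref{eqReg}, we get
\begin{align}
R^{-2}\sum_{|z|\le4R/3}\int D_t(z)\,dt
&\le CR^{1/2}\sum_s\Big(\frac sR\Big)^{\alpha}\,\frac rs\,\Big(\frac sR\Big)^{1-\beta/2}+C\epsilon\,\ED^{1/2}\notag\\
&\le C\epsilon R^{1/2}\big(\epsilon^{\alpha-\beta/2}+o(1)\big).\label{eqYoung}
\end{align}

\emph{Step 4: conclusion.} Fix $\theta>0$. Choose $\ell\in(0,1/10)$ so that $\psi$ varies by at most $\theta R^{1/2}$ over distances $\ell R$, and take $\epsilon<\ell/2$.

Call a site $z$, with $|z|\le4R/3$, \emph{bad for $t$} if $t\in T(z)$ and either $t+\delta\notin T(z)$ or $D_t(z)>\theta R^{1/2}$. Since $T(z)$ is an interval, \eref{eqYoung} shows that the number of bad sites, integrated over $t$, is at most
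\[
C\epsilon R^2\big(\epsilon+\theta^{-1}\epsilon^{\alpha-\beta/2}+o(1)\big).
\]
On the other hand, for each point $x\in\Gamma_t$ there are at least $c\ell\epsilon R^2$ sites that lie within $\ell R$ of $x$ and within $r/2$ of $\Gamma_t$. All of them satisfy $t\in T(z)$.

So, outside a set of $t$ of measure at most $C_\theta(\epsilon+\epsilon^{\alpha-\beta/2})+o(1)$, every point of $\Gamma_t$ is within $\ell R$ of a site with $t,t+\delta\in T(z)$ and $D_t(z)\le\theta R^{1/2}$. For large $R$, the values of $\psi$ at two such sites differ by at most $3\theta R^{1/2}$. This follows from \eref{eqCompare} and $\ED=o(R^{1/2})$ if $|z-z'|>2r$, and from the choice of $\ell$ otherwise. Hence $\Osc_{\Gamma_t}(\psi)\le5\theta R^{1/2}$. Letting $R\to\infty$ and then $\epsilon\to0$ proves \eref{eqConst}.
\end{proof}

\subsubsection{Record scales}
It is enough to treat large $q$, so assume $q\ge8$ and $\frac12+\frac3q\le\beta$. Put $m(r)=\|\Theta(0,r)\|_q$. For dyadic $r\le R$ let
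\[
\Theta^*(R,r)=\max\{\Theta(z,2r):z\in r\Z^2,\ |z|\le4R\}.
\]
Then $\|\Theta^*(R,r)\|_q\le C(R/r)^{2/q}m(2r)$. For $|z|\le3R$ and $u$ harmonic in $\Lambda(z,5r)$,
\begin{equation}\label{eqStar}
o_r(z)^2\le\Theta^*(R,r)\,\ED\big(u;\Lambda(z,5r)\big).
\end{equation}

Suppose that the theorem is false. Then there is a sequence of dyadic $R$ along which
\begin{equation}\label{eqRecord}
R^{1/2}m(R)\to\infty\qquad\text{and}\qquad m(r)\le(R/r)^{1/2}m(R)\ \text{ for all dyadic }r\le R .
\end{equation}

\emph{Step 1: $\Theta(0,R)/m(R)\to0$ in probability along this sequence.} Otherwise there is $\delta>0$ such that $\P[\Theta(0,R)\ge\delta m(R)]\ge\delta$ along a subsequence. Put
\[
Z_R=\max_{r\le R/16}\,(r/R)^\beta\,\Theta^*(R,r)/m(R),
\]
the maximum being over dyadic $r$. By \eref{eqRecord}, $\E[Z_R^q]\le C\sum_r(r/R)^{q\beta-2-q/2}\le C$. By Kolmogorov's criterion, the $\alpha$-H\"older norms of $\Psi_R$ on $[-2,2]^2$ are tight. So for $N$ large, the event that $\Theta(0,R)\ge\delta m(R)$ while $Z_R$ and this H\"older norm are at most $N$ has probability at least $\delta/2$.

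By the theorems of Donsker and Skorokhod, we may realize one medium for each $R$ on a common probability space, so that $\Psi_R\to\sigma\Psi$ locally uniformly, almost surely. With probability at least $\delta/2$, the event above occurs for infinitely many $R$.

For these $R$ take $u$ extremal in \eref{defTheta}, normalized to have minimum $0$ and maximum $1$ on $\Lambda(0,R)$. Its energy is $1/\Theta(0,R)\le1/(\delta m(R))=o(R^{1/2})$. Summing \eref{eqStar} over $z$ gives
\[
\sum_{|z|\le3R/2}o_r(z)^2\le Cr^2\,\frac{\Theta^*(R,r)}{\Theta(0,R)}\le\frac{CN}{\delta}\,r^2(R/r)^\beta ,
\]
which is \eref{eqReg}. Proposition \ref{propLimit} now contradicts theorem \ref{thLevel}.

\emph{Step 2: uniform integrability.} Let $M\ge4$ be dyadic and $r=R/M$. Let $u$ be harmonic in $\Lambda(0,2R)$. For $M\le k\le2M-2$, the maximum principle bounds $\Osc_{\Lambda(0,R)}(u)$ by the sum of $o_r(z)$ over the $z\in r\Z^2$ with $|z|=kr$. Summing over $k$ and using the Cauchy--Schwarz inequality gives
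\begin{equation}\label{eqAverage}
\Theta(0,R)\le CM^{-2}\sum_{z\in r\Z^2,\ |z|\le2R}\Theta(z,r).
\end{equation}
The variables $\Theta(z,r)$ and $\Theta(z',r)$ are independent if both coordinates of $z-z'$ exceed $4r$ in absolute value. Let $Y$ be the largest value of $\min(\Theta(z,r),\Theta(z',r))$ over such pairs in \eref{eqAverage}. Let $Y^*$ be the largest term of the sum. All terms are at most $Y$, except at most $CM$ of them, which lie in the rows or columns near the largest one. Thus
\[
\Theta(0,R)\le C_0Y+C_0M^{-1}Y^* .
\]
By \eref{eqRecord}, $\|Y^*\|_q\le CM^{2/q+1/2}m(R)$. So we can fix $M$ such that $C_0M^{-1}\|Y^*\|_q\le m(R)/2$.

For independent $\Theta,\Theta'$ one has $\E[\min(\Theta,\Theta')^{2q}]\le\E[\Theta^q]\,\E[\Theta'^q]$. Hence $\|Y\|_{2q}\le C_Mm(R)$. The variables $\min(\Theta(0,R),C_0Y)/m(R)$ are thus bounded in $L^{2q}$, and by step 1 they tend to $0$ in $L^q$. We obtain $m(R)\le o(m(R))+m(R)/2$, which is a contradiction. This proves theorem \ref{thOsc}. \qed

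\subsection{Super-diffusive behavior}
\subsubsection{The Green function of a box}
For dyadic $R\ge2$, let $A_R$ be the smallest number $\ge1$ such that, for both $L$ and $L^*$ and all dyadic $r\le R$,
\[
\Theta^*(R,r)\le a(r):=A_RR^{1/4}r^{-3/4}.
\]
By theorem \ref{thOsc}, for $q>8$ we have $\|A_R\|_q\le1+C_q\sum_r(r/R)^{1/4-2/q}$. So every moment of $A_R$ is bounded uniformly in $R$.

\begin{Proposition}\label{propGreen}
For both $L$ and $L^*$, and all $x,y$,
\begin{equation}\label{eqGreen}
G_R(x,y)\le CA_RR^{1/4}(1+|x-y|)^{-3/4},\qquad E_x[\tau(R)]\le CA_RR^{3/2}.
\end{equation}
\end{Proposition}
\begin{proof}
The second bound follows from the first by summation. For the first we may assume $|x|<R$. We enlarge the domain by killing the walk at distance $2R$ from $x$, and we take $x$ as the origin. The resulting Green function $g$ vanishes for $|y|\ge2R$, and $L^*g=-1_{\{0\}}$ for $|y|<2R$. Put $M(k)=\max_{|y|\ge k}g(y)$. By the maximum principle this maximum is attained on $\{|y|=k\}$.

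Let $\Phi(s)=\int_0^s\min(s',\ell)\,ds'$, and expand the identity $\sum_yL^*\Phi(g)(y)=0$. The first order terms add up to $-\min(g(0),\ell)$. The remainders are nonnegative by convexity. An edge with both values at most $\ell$ contributes $\frac12|\nabla g|^2$ to them. Taking $\ell=M(k)$ gives
\begin{equation}\label{eqEnergy}
\ED\big(g;\{|y|\ge k\}\big)\le2M(k).
\end{equation}
If $s$ is dyadic and $s\le|y|\le2R-s$, then
\begin{equation}\label{eqLocal}
\Osc_{\Lambda(y,\lceil s/16\rceil)}(g)^2\le Ca(s)\,\ED\big(g;\Lambda(y,\lceil s/2\rceil)\big).
\end{equation}
This is \eref{eqStar} when $s\ge16$. It is trivial for smaller $s$, since $a(1)\ge1$.

Let $2\le k\le R$ be dyadic. Each dyadic annulus in $\{k\le|y|\le R\}$ is covered by a connected chain of boundedly many of the boxes in \eref{eqLocal}. So by \eref{eqEnergy}, the oscillation of $g$ on $\{k\le|y|\le R\}$ is at most $C(a(k)M(k/2))^{1/2}$.

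To reach the boundary, let $\bar g(s)$ be the mean of $g(2R-s,j)$ over $|j|\le R$. For dyadic $s\le R/2$, cover each horizontal segment from $2R-2s$ to $2R-s$ by boundedly many boxes of \eref{eqLocal}. Each edge is used for at most $Cs$ values of $j$, so
\[
|\bar g(2s)-\bar g(s)|\le C\big(a(s)M(k/2)\,s/R\big)^{1/2}.
\]
The same bound with $s=1$ holds for $\bar g(1)$, because $\bar g(0)=0$. Since $a(s)s/R=a(R)(s/R)^{1/4}$, summing gives $\bar g(R)\le C(a(R)M(k/2))^{1/2}$. Altogether
\[
M(k)\le C\big(a(k)M(k/2)\big)^{1/2}.
\]
Also $M(0)\le M(2)+CM(0)^{1/2}$ by \eref{eqEnergy}, which gives $M(1)\le M(0)\le Ca(1)$. Hence $S=\max_kM(k)/a(k)$, over dyadic $k\le R$, satisfies $S\le C+C\sqrt S$. So $S\le C$.
\end{proof}

\subsubsection{Mean squared displacement: theorem \ref{thMSD}}
\emph{A Poincar\'e inequality.} Let $r\ge2$ be dyadic and $Q=[0,r)^2\cap\Z^2$, and let $\bar u$ denote the mean of $u$ on $Q$. We claim that for every function $u$,
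\begin{equation}\label{eqPoincare}
\sum_Q(u-\bar u)^2\le CA_{2r}^2\Big(r^{3/2}\ED\big(u;\Lambda(0,2r)\big)+r^3\sum_{|z|<2r}|Lu(z)|^2\Big).
\end{equation}
Let $v=-G_{2r}Lu$. By proposition \ref{propGreen}, the row and column sums of $G_{2r}$ are at most $K=CA_{2r}r^{3/2}$. With $\ell^2$ norms on $\{|z|<2r\}$, this gives $\|v\|\le K\|Lu\|$ and $\ED(v;\Z^2)=-2\langle v,Lv\rangle\le2K\|Lu\|^2$. The function $u-v$ is harmonic in $\Lambda(0,2r)$, and $\Theta(0,r)\le CA_{2r}r^{-1/2}$. Applying \eref{defTheta} to $u-v$ proves \eref{eqPoincare}.

\emph{The upper bound.} We use the resolvent method of \cite{KV86}. Let $R$ be dyadic with $R^{3/2}\le t<(2R)^{3/2}$, and put $\lambda=R^{-3/2}$. Let $\chi$ be the bounded stationary solution of $\lambda\chi-L\chi=b_1$. Then $u(z)=z_1+\chi(z)$ satisfies $Lu=\lambda\chi$. Multiplying the equation by $\chi$ and taking expectations, we get
\[
D:=1+\lambda\E[\chi(0)^2]+\sum_{i=1}^2\E\big[(\chi(e_i)-\chi(0))^2\big]\le1+2\,\E[b_1(0)\chi(0)].
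\]
By stationarity, the last expectation is unchanged if we average over $[0,R)^2$. Let $\Pi_r$ denote averaging over the squares of the dyadic partition of side $r$, and write
\[
b_1=\Pi_Rb_1+\sum_{2\le r\le R}(\Pi_{r/2}-\Pi_r)b_1 .
\]
The first term contributes at most $CR^{-1/2}(D/\lambda)^{1/2}=CR^{1/4}D^{1/2}$.

On a square $Q$ of side $r$, the term of index $r$ equals some $\delta_Q$ on the upper half and $-\delta_Q$ on the lower half, with $\|\delta_Q\|_4\le Cr^{-1/2}$. It is orthogonal on $Q$ to the constants and to $z_1$. So in its product with $\chi$ we may replace $\chi$ by $u-\bar u$. By \eref{eqPoincare} and the Cauchy--Schwarz inequality, this term contributes at most
\[
C\|\delta_Q\|_4\|A_{2r}\|_4\big(r^{3/2}D+r^3\lambda D\big)^{1/2}\le Cr^{1/4}D^{1/2}.
\]
Summing over $r$ gives $D\le1+CR^{1/4}D^{1/2}$, so $D\le CR^{1/2}$.

The first coordinate of the walk is
\[
y^1_t=M_t+\lambda\int_0^t\chi(y_s)\,ds-\chi(y_t)+\chi(0),
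\]
where $M_t$ is the martingale part of $u(y_t)$. By stationarity $\EE[M_t^2]\le CtD$. Each of the other terms has second moment at most $C\,\E[\chi(0)^2]\le CtD$. The second coordinate has the same law as the first, so $\EE[|y_t|^2]\le Ct^{4/3}$ for $t\ge1$.

For the supremum, take $t=2^n$ and use dyadic chaining down to intervals of length $1$. On these the displacement is at most the number of jumps. Since the increments are stationary,
\[
\EE\big[\sup_{s\le t}|y_s|^2\big]^{1/2}\le C\sum_{j=0}^n\big(2^{n-j}\,2^{4j/3}\big)^{1/2}\le Ct^{2/3}.
\]

\emph{The lower bound.} This is the Cram\'er--Rao inequality. Put $\varphi(v)=\ln\E[e^{v\xi_0}]$. Tilt the law of each $\xi_j$ by the density $e^{v\xi_j-\varphi(v)}$. The counting measure is still invariant, so the medium seen from the walk is still stationary, and the mean of $y_t^1$ becomes $t\varphi'(v)$.

Let $N_t$ be the number of rows visited up to time $t$, and let $\Sigma_t$ be the sum of the $\xi_j$ over these rows. The likelihood of a path involves only the $\xi_j$ of the rows it visits. Therefore
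\[
\EE\big[e^{v\Sigma_t-N_t\varphi(v)}\big]=1,\qquad\EE\big[y^1_t\,e^{v\Sigma_t-N_t\varphi(v)}\big]=t\varphi'(v).
\]
The variables $N_t$, $|\Sigma_t|$ and $|y_t|$ are at most one plus a Poisson variable, so we may differentiate at $v=0$. This gives $\EE[\Sigma_t^2]=\sigma^2\EE[N_t]$ and $\EE[y_t^1\Sigma_t]=\sigma^2t$. The upper bound gives $\EE[N_t]\le Ct^{2/3}$. Hence
\[
\EE\big[(y^1_t)^2\big]\ge\frac{\sigma^2t^2}{\EE[N_t]}\ge C^{-1}t^{4/3}.\qed
\]

\subsubsection{Exit times: theorem \ref{thExit}}
The first bound in \eref{eqExit} follows from proposition \ref{propGreen}.

The walk needs at least $r$ jumps to exit, so $E_0[\tau(r)]\ge r/2$. For the second bound we may therefore assume that $t:=2\epsilon r^{3/2}\ge1$. If $E_0[\tau(r)]\le t/2$, then $P_0[\tau(r)\le t]\ge\frac12$. By theorem \ref{thMSD},
\[
\PP[\tau(r)\le t]\le Ct^{4/3}r^{-2}\le C\epsilon^{4/3},
\]
which proves the second bound.

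These estimates show that, for each small $\delta>0$, each of $E_0[\tau(r)]$ and $\tau(r)$ falls outside $[r^{3/2-\delta},r^{3/2+\delta}]$ with probability at most $Cr^{-\delta}$. The almost sure statements follow from the Borel--Cantelli lemma along dyadic $r$, and from monotonicity in $r$. \qed

\subsubsection{Transition probabilities: theorem \ref{thSpread}}
Let $r$ be the smallest dyadic integer with $r\ge2(1+|x|)$. By \eref{eqGreen}, the expected time spent at $x$ before $\tau(r)$ is at most $CA_rr^{-1/2}$. For dyadic $R\ge r$, by the Markov property, the expected time spent there between $\tau(R)$ and $\tau(2R)$ is at most $CA_{2R}R^{-1/2}$. Summing the $L^q$ norms gives the bound on $G(0,x)$.

For \eref{eqSpread} we may assume that $\epsilon$ is small. Put $\ell=t^{2/3}$, $h=\epsilon^{7/4}t\ge1$ and $\theta=\epsilon^{1/8}$. Let $R$ be dyadic in $[\ell/\theta,2\ell/\theta)$. By theorem \ref{thMSD} and stationarity of the increments, the event
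\[
\{\tau(R)\le2t\}\cup\Big\{\sup_{s\le h}|y_{t+s}-y_t|>\epsilon\ell\Big\}
\]
has $\PP$-probability at most $C\epsilon^{1/4}$. It does not depend on $z$.

Outside this event, if $|y_t-z|\le\epsilon\ell$, then one of two things happens before $\tau(R)$.
\begin{itemize}
\item The walk spends a time at least $t$ within $\theta\ell$ of $z$.
\item The walk is at some moment farther than $\theta\ell$ from $z$, and afterwards spends a time at least $h$ within $2\epsilon\ell$ of $z$.
\end{itemize}
By \eref{eqGreen} and Markov's inequality, the sum of the $P_0$-probabilities of these two events is at most
\[
CA_RR^{1/4}\Big(\frac{(\theta\ell)^{5/4}}{t}+\frac{(\theta\ell)^{-3/4}(\epsilon\ell)^2}{h}\Big)\le CA_R\,\epsilon^{1/8},
\]
uniformly in $z$. Taking expectations proves \eref{eqSpread}. \qed

\end{document}
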